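\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\id}{\mathrm{id}}
\newcommand{\N}{\mathcal N}
\newcommand{\Sm}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bj}{\mathbf j}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\av}[1]{\langle\Psi|#1|\Psi\rangle}

\begin{document}

\title{\Large\bf Second-Order Quantum Coding\\ via Reverse Hypercontractivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

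\begin{abstract}
Two classical theorems describe channel coding at a fixed error probability.
The optimal log code size lies within $O(\sqrt n)$ of $n$ times the capacity
(Wolfowitz), and the coefficient of $\sqrt n$ is a Gaussian quantile
(Strassen). We decide both statements for the transmission of quantum
information. The first holds for every finite-dimensional channel, in the form
that the optimal log code size is within $O(\sqrt n\ln d)$ of the $n$-letter
coherent information, where $d$ is the output dimension. The proof extends the
smoothing-out method of Liu, van Handel and Verd\'u to entangled inputs,
through a reverse hypercontractive inequality that needs no product state. It
removes the logarithmic loss of the quantum blowing-up lemma, and it also gives
$O(\sqrt n)$ converses for classical and private communication. The second
statement is false, even for degradable channels. We exhibit one on which the
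normal approximation is strictly exceeded at every error probability. This
disproves a conjecture of Tomamichel, Berta and Renes.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Overview}

How many qubits can be sent through $n$ uses of a noisy channel if an error
$\epsilon$ is tolerated? For bits and classical channels, the answer came in
three stages. Shannon identified the term linear in $n$. Wolfowitz \cite{Wolf}
showed that the correction is $O(\sqrt n)$ for every $\epsilon\in(0,1)$.
Strassen \cite{Str} computed its coefficient from the central limit theorem.

For qubits, the first stage is the Lloyd--Shor--Devetak theorem
\cite{Lloyd,Shor,Dev}. The later stages have been much harder to reach, because
the input may be entangled across all $n$ uses. The output is then not a
product state, and the usual limit theorems do not apply to it. Even the fact
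that the linear term is independent of $\epsilon$ was proved for general
channels only recently \cite{CT,BT}.

This paper treats the second and third stages. We prove the analogue of
Wolfowitz's theorem for all channels, using the smoothing-out method that Liu,
van Handel and Verd\'u \cite{LvHV} devised for classical network problems. We
then show that the conjectured analogue of Strassen's theorem is false.

\subsection{Strong converses, second-order bounds, and the normal approximation}

Let $\N(\rho)=\Tr_E U\rho U^\dagger$ be a channel with Stinespring isometry
$U:A\to B\otimes E$, and let $\N^c(\rho)=\Tr_B U\rho U^\dagger$. An
\emph{$(n,M)$ code} consists of an encoding channel $\mathcal E$ from
$\mathbb C^M$ to $A^n$ and a decoding channel $\mathcal D$ from $B^n$ to
$\mathbb C^M$. Its fidelity is
\[
 F=\Tr\big[\phi\,(\id_R\otimes\mathcal D\circ\N^{\otimes n}\circ\mathcal E)(\phi)\big],
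\]
where $\phi$ is the maximally entangled state on $R\otimes\mathbb C^M$ and
$\dim R=M$. Let $M^*(n,\epsilon)$ be the largest $M$ for which
$F\ge1-\epsilon$ is possible. The $n$-letter coherent information and the
quantum capacity are
\[
 Q_n=\max_\rho\big\{H(\N^{\otimes n}(\rho))-H((\N^c)^{\otimes n}(\rho))\big\},
 \qquad Q=\lim_n\frac{Q_n}n=\sup_n\frac{Q_n}n .
\]
The channel is \emph{degradable} if $\N^c$ is obtained from $\N$ by applying a
further channel. In that case $Q_n=nQ_1$ \cite{DS}.

For an input $\rho$, let $V(\rho)$ be the variance of
\begin{equation}\label{eq:h}
 h_\rho=-\ln\N(\rho)\otimes1+1\otimes\ln\N^c(\rho)
\end{equation}
in the state $U\rho U^\dagger$. This is the coherent information variance. Let
$V_{\min}$ and $V_{\max}$ be its extreme values over the inputs that attain
$Q_1$. Put $V_\epsilon=V_{\min}$ for $\epsilon\le\frac12$ and
$V_\epsilon=V_{\max}$ otherwise. Beigi, Datta and Leditzky \cite{BDL} and
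Tomamichel, Berta and Renes \cite{TBR} proved that
\begin{equation}\label{eq:tbr}
 \ln M^*(n,\epsilon)\ge nQ_1+\sqrt{nV_\epsilon}\,\Phi^{-1}(\epsilon)+O(\ln n),
\end{equation}
where $\Phi$ is the standard normal distribution function. The latter authors
conjectured that \eqref{eq:tbr} is tight to second order for degradable
channels (see the discussion after Result~5 in the arXiv version of
\cite{TBR}).

Earlier converses fall into three groups.
\begin{enumerate}
\item \emph{Special classes of channels.} The bound \eqref{eq:tbr} is tight for
qubit dephasing \cite{TBR}. Wilde \cite{Wilde} recently obtained second-order
asymptotics for the erasure channel. Song and Fang \cite{SF} did so for
classical communication over several classes of quantum channels.
\item \emph{No-cloning arguments.} For degradable channels and
$\epsilon<\frac12$, Morgan and Winter \cite{MW} proved
$\ln M^*(n,\epsilon)\le nQ+O(\sqrt{n\ln n})$. Kondra et al.\ \cite{Kon} proved
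an exponential strong converse for this class.
\item \emph{General strong converses.} Cheng and Tomamichel \cite{CT} proved
the exponential strong converse for all channels, by showing that the
regularized R\'enyi capacities are continuous with an explicit modulus. Beigi
and Tomamichel \cite{BT} proved it with a quantum blowing-up lemma, which turns
a code of low fidelity into one of high fidelity. When both fidelities are
fixed, their estimates give a loss of order $\sqrt n\ln n$ in $\ln M$.
\end{enumerate}
To our knowledge, no bound of order $\sqrt n$ was available for general
channels. Our first result gives one in both directions. Throughout,
$d=\dim B\ge2$ and
\begin{equation}\label{eq:Delta}
 \Delta_n(L):=\big(14\sqrt{nL}+2L\big)\ln d .
\end{equation}

\begin{thm}\label{thm:main}
For every finite-dimensional channel, every $n\ge1$ and every
$\epsilon\in(0,1)$,
\[
 Q_n-4\Delta_n\Big(\ln\frac{11}\epsilon\Big)\le\ln M^*(n,\epsilon)
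 \le Q_n+\Delta_n\Big(\ln\frac1{1-\epsilon}\Big).
\]
\end{thm}

Thus $\ln M^*(n,\epsilon)\le nQ+O(\sqrt n)$ for all channels, and
$\ln M^*(n,\epsilon)=nQ+O(\sqrt n)$ for all degradable ones. In the regime
$\epsilon\to1$, the $\sqrt n$ term of the upper bound is optimal in $d$ and
$\epsilon$ up to a universal factor. To see this, apply \eqref{eq:tbr} to the
erasure channel with erasure probability $\frac14$, for which
$V_\epsilon=\frac34\ln^2(d-1)$.

So the conjecture has the right order. Our second result shows that it can have
the wrong coefficient.

\begin{thm}\label{thm:false}
There is a degradable channel with $\dim A=10$ and $Q>0$ such that, for every
$\epsilon\in(0,1)$,
\[
 \liminf_{n\to\infty}\frac{\ln M^*(n,\epsilon)-nQ}{\sqrt n}
 >\sqrt{V_\epsilon}\,\Phi^{-1}(\epsilon).
\]
\end{thm}

For this channel the two theorems give
$\ln M^*(n,\frac12)=nQ+\Theta(\sqrt n)$. Since $\Phi^{-1}(\frac12)=0$, no other
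definition of the dispersion, regularized or not, can restore the normal
approximation. In a family of such channels we find the limiting coefficient
for $\epsilon<\frac12$: it is $\sqrt{V_{\min}}\,\Phi^{-1}(2\epsilon)$
(Theorem~\ref{thm:half}).

We do not determine the exact coefficient of $\sqrt n$ for a general degradable
channel, and we do not estimate $nQ-Q_n$. Our examples have many optimal
inputs, so they say nothing about channels whose optimal input is unique.

\subsection{``Smoothing out'' without product states}

The method of \cite{LvHV} has two steps. One first averages a decoding test $f$
with a Markov semigroup $T_t$. Under a product measure, reverse
hypercontractivity \cite{MOS} gives
\begin{equation}\label{eq:classical}
 \EE\ln T_tf\ge\Big(1+\frac1t\Big)\ln\EE f,\qquad 0\le f\le1 .
\end{equation}
One then inserts $T_tf$ into the variational formula for relative entropy. The
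averaging costs $O(nt)$, so $t\asymp n^{-1/2}$ gives a converse with an
$O(\sqrt n)$ remainder. This improves on the logarithmic losses of the
blowing-up method \cite{AGK}. Beigi, Datta and Rouz\'e \cite{BDR} extended the
argument to quantum product states.

With entangled inputs there is no product state to work with. We obtain a
substitute for \eqref{eq:classical} from two ingredients.
\begin{enumerate}
\item \emph{The image projector.} All joint outputs of receiver and environment
lie in the range of $P^{\otimes n}$, where $P=UU^\dagger$. For a given test,
the best output is an eigenvector of the test compressed to this range. We take
this viewpoint from \cite{BT}, where $P^{\otimes n}$ is then approximated by a
polynomial of low degree.
\item \emph{Complex interpolation.} We place $P^{\otimes n}$ at the centre of
the analytic family $(P+z(1-P))^{\otimes n}$, $|z|\le1$. On a short arc around
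$z=1$, these operators disturb a test no more than the depolarizing semigroup
does. The harmonic measure of that arc plays the role of $t$ in
\eqref{eq:classical}.
\end{enumerate}
Both halves of Theorem~\ref{thm:main} follow from the resulting inequality. The
lower bound in Theorem~\ref{thm:false} is a separate code construction.

\subsection{Organization}

Section~\ref{sec:prelude} proves the reverse hypercontractive inequality for a
single test. Section~\ref{sec:fano} deduces Theorem~\ref{thm:main}, with
applications to error exponents and to classical and private communication.
Section~\ref{sec:false} proves Theorem~\ref{thm:false} and measures the size of
the failure. Two elementary lemmas are proved in Appendix~\ref{app}.

\subsection{Notation}

All spaces are finite-dimensional, logarithms are natural, and identity factors
are often omitted. The fidelity of two states is
$\|\sqrt\rho\sqrt\sigma\|_1^2$. For a vector $\xi$, we write $\xi_E$ for the
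marginal of $\ket\xi\bra\xi$ on $E$. We put $U_n=U^{\otimes n}$ and
$P^\perp=1-P$. Negative powers and logarithms are taken on supports.

We use two standard inequalities. Averaging over the Weyl unitaries of a system
$K$ gives
\begin{equation}\label{eq:twirl}
 Y\le(\dim K)\,1_K\otimes\Tr_KY\qquad\text{for }Y\ge0 .
\end{equation}
For a state $\rho$ and operators $\sigma,G\ge0$ whose supports contain that of
$\rho$,
\begin{equation}\label{eq:dv}
 D(\rho\|\sigma)\ge\Tr\rho\ln G-\ln\Tr\sigma G .
\end{equation}
This is the variational bound of \cite{Petz}. It follows by measuring in an
eigenbasis of $G$ and applying Jensen's inequality.

\section{Prelude: Smoothing a Single Test}\label{sec:prelude}

\subsection{Setup}

Let $R$ be any reference system. A \emph{test} is an operator $0\le T\le1$ on
$R\otimes B^n$. Its \emph{value} is $\|U_n^\dagger TU_n\|$, the largest
probability with which it accepts a channel output. An \emph{optimal output}
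for $T$ is a vector $\Psi=U_n\psi$, where $\psi\in R\otimes A^n$ is a unit
eigenvector of $U_n^\dagger TU_n$ for its largest eigenvalue.

We smooth with the depolarizing semigroup. Put
\[
 \mathcal T_iY=\frac{1_{B_i}}d\otimes\Tr_{B_i}Y,\qquad
 \Sm_t^{(i)}=e^{-t}\id+(1-e^{-t})\mathcal T_i,\qquad
 \Sm_t=\Sm_t^{(1)}\cdots\Sm_t^{(n)} .
\]
The map $\Sm_t$ is completely positive and unital, and it does not act on $R$.

No analogue of \eqref{eq:classical} holds for all outputs. For the noiseless
qubit channel, the test $T=\ket{0^n}\bra{0^n}$ accepts
$(\ket{0^n}+\ket{1^n})/\sqrt2$ with probability $\frac12$. Yet the mean of
$\ln\Sm_tT$ in this state is at most $-\frac n2\ln2$. We will therefore prove
the inequality for optimal outputs only, which is enough for coding.

\subsection{Small perturbations}

For $z\in\mathbb C$, define $Z(z)=(P+zP^\perp)^{\otimes n}$ on $B^nE^n$. Then
$Z(0)=P^{\otimes n}$, and $Z(z)$ is a contraction when $|z|\le1$. Fix
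\[
 s:=\frac1{2\ln d}\in(0,1),\qquad\text{so that }d^{2s}=e .
\]
Working with the power $T^s$ is what makes the final bound logarithmic in $d$.

\begin{lem}\label{lem:local}
Let $\delta>0$, $|z-1|\le\delta$ and $t=\ln(1+e\delta)$. For every test $T$,
\[
 Z(z)\,T^s\,Z(z)^\dagger\le e^{(1+e)n\delta}\,(\Sm_tT)^s .
\]
\end{lem}

\begin{proof}
Let $Y\ge0$ act on $R\otimes B^n$, and let $Z_i=1+(z-1)P_i^\perp$. By the
operator Cauchy--Schwarz inequality,
\[
 Z_iY^sZ_i^\dagger\le(1+\delta)Y^s+(1+\delta^{-1})\,\delta^2P_i^\perp Y^sP_i^\perp .
\]
By \eqref{eq:twirl} we have $Y\le d^2\mathcal T_iY$. Since $x^s$ is operator
monotone, $Y^s\le e(\mathcal T_iY)^s$. The right side acts trivially on
$B_iE_i$, so it commutes with $P_i^\perp$. Hence
$P_i^\perp Y^sP_i^\perp\le e(\mathcal T_iY)^s$. Operator concavity of $x^s$ now
gives
\[
 Z_iY^sZ_i^\dagger\le(1+\delta)\big[Y^s+e\delta(\mathcal T_iY)^s\big]
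 \le(1+\delta)(1+e\delta)\,(\Sm_t^{(i)}Y)^s .
\]
The operator $\Sm_t^{(i)}Y$ again acts only on $R\otimes B^n$. So we may apply
this bound for $i=1,\dots,n$ in turn, starting from $Y=T$.
\end{proof}

\subsection{Reverse hypercontractivity}

Put $\kappa=\pi(1+e)$. The following operator inequality is our main tool.

\begin{thm}\label{thm:rhc}
Let $\theta\in(0,1)$ and $t=\ln(1+e\pi\theta)$. For every test $T$,
\[
 P^{\otimes n}\,T\,P^{\otimes n}\le e^{\kappa n\theta^2}(\Sm_tT)^{s\theta}.
\]
\end{thm}

\begin{proof}
We use Stein's interpolation method \cite{Stein}. On the strip
$0\le\operatorname{Re}\zeta\le1$, define
\[
 z(\zeta)=\frac{\sin\frac\pi2(\zeta-\theta)}{\sin\frac\pi2(\zeta+\theta)} .
\]
The denominator does not vanish on the strip, and $z(\theta)=0$. For
$\zeta=x+iy$,
\[
 \big|\sin\tfrac\pi2(\zeta+\theta)\big|^2-\big|\sin\tfrac\pi2(\zeta-\theta)\big|^2
 =\sin\pi x\,\sin\pi\theta\ge0,
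\]
so $|z(\zeta)|\le1$. On the line $x=1$ we have $z(\zeta)=w/\bar w$, where
\[
 w=\cos\tfrac{\pi\theta}2\cosh\tfrac{\pi y}2
 +i\sin\tfrac{\pi\theta}2\sinh\tfrac{\pi y}2 .
\]
As $|\arg w|\le\pi\theta/2$, we get $|z(\zeta)-1|\le\pi\theta$ on this line.

Fix $\eta>0$ and put $G=\Sm_tT+\eta1$. The function
\[
 K(\zeta)=G^{-s\zeta/2}\,Z(z(\zeta))\,T^{s/2}
\]
is bounded and analytic on the strip. For $x=0$ it is a product of
contractions. For $x=1$, Lemma~\ref{lem:local} with $\delta=\pi\theta$ gives
$ZT^sZ^\dagger\le e^{\kappa n\theta}G^s$, and therefore
$\|K(\zeta)\|^2\le e^{\kappa n\theta}$. The three-lines theorem yields
$\|K(\theta)\|^2\le e^{\kappa n\theta^2}$. Equivalently,
\[
 P^{\otimes n}T^sP^{\otimes n}\le e^{\kappa n\theta^2}G^{s\theta}.
\]
Now use $T\le T^s$ and let $\eta\downarrow0$.
\end{proof}

Optimizing over $\theta$ gives the form that we will use.

\begin{cor}\label{cor:smooth}
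For every $L>0$ there is $t>0$, depending only on $n$ and $L$, with the
following property. Let $T$ be a test of value $v>0$ with optimal output
$\Psi$, and let $G=\Sm_tT$. Then $\Psi$ lies in the support of $G$, and
\begin{align}
 \av{\ln G}&\ge-\Delta_n(L)\qquad\text{if }v\ge e^{-L},\label{eq:mean}\\
 \av{1\{G<e^{-\Delta_n(L)}\}}&\le e^{-L}/v .\label{eq:tail}
\end{align}
\end{cor}

\begin{proof}
Take $\theta=x/(1+x)$ with $x=\sqrt{L/(\kappa n)}$, and put $\lambda=s\theta$.
Since $2\sqrt\kappa<7$,
\[
 \kappa n\theta+\frac L\theta\le2\sqrt{\kappa nL}+L\le s\Delta_n(L).
\]
Thus $\kappa n\theta^2\le\lambda\Delta_n(L)-L$. As $\Psi$ is an eigenvector of
$P^{\otimes n}TP^{\otimes n}$ with eigenvalue $v$, Theorem~\ref{thm:rhc} gives
$v\ket\Psi\bra\Psi\le e^{\lambda\Delta_n(L)-L}G^\lambda$. Hence $\Psi$ lies in
the support of $G$, and
\[
 \av{G^{-\lambda}}\le e^{\lambda\Delta_n(L)-L}/v .
\]
Jensen's inequality gives \eqref{eq:mean}, and Markov's inequality gives
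\eqref{eq:tail}.
\end{proof}

\section{Second-Order Quantum Fano Inequality}\label{sec:fano}

An $(n,M)$ code of fidelity $F$ defines the test
$T=(\id\otimes\mathcal D^\dagger)(\phi)$. Its value is at least $F$. Since
$\mathcal D^\dagger$ and $\Sm_t$ are unital,
\begin{equation}\label{eq:trR}
 \Tr_RT=\Tr_R\Sm_tT=\frac{1_{B^n}}M .
\end{equation}
These are the only properties of the code that we need in this section.

\subsection{The converse}

\begin{thm}\label{thm:fano}
Consider an $(n,M)$ code with $F\ge1-\epsilon$, and let $\Psi$ be an optimal
output for its test. Then
\[
 \ln M\le H(\Psi_{B^n})-H(\Psi_{E^n})+\Delta_n\Big(\ln\frac1{1-\epsilon}\Big).
\]
\end{thm}

\begin{proof}
Take $G$ from Corollary~\ref{cor:smooth} with $L=\ln\frac1{1-\epsilon}$. Since
$\Psi$ is pure,
\begin{align*}
 H(\Psi_{B^n})-H(\Psi_{E^n})&=D(\Psi_{RB^n}\|1_R\otimes\Psi_{B^n})\\
 &\ge\av{\ln G}-\ln\Tr(1_R\otimes\Psi_{B^n})G\\
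 &\ge-\Delta_n(L)+\ln M .
\end{align*}
The first inequality is \eqref{eq:dv}. The second uses \eqref{eq:mean} and
\eqref{eq:trR}.
\end{proof}

As $\Psi$ is a channel output, the entropy difference is at most $Q_n$. This
proves the upper bound in Theorem~\ref{thm:main}.

\subsection{Amplification and achievability}

Our codes come from the one-shot coding theorem of Morgan and Winter.

\begin{prop}[{\cite[Proposition 20]{MW}}]\label{prop:oneshot}
Let $\Psi=U_n\psi$ for a unit vector $\psi\in R\otimes A^n$, and let
$0<u'<u<1$. Suppose that a state $\omega$ on $RE^n$ has fidelity at least $u$
with $\Psi_{RE^n}$, and that $\omega\le1_R\otimes\sigma$ for some $\sigma\ge0$
with $\Tr\sigma\le e^{-m}$. Then there is an $(n,M)$ code with $F\ge u'$ and
\[
 \ln M\ge m-4\ln\frac3{u-u'} .
\]
\end{prop}

The original statement, in the form recorded in \cite[Fact 1]{BT}, gives
$F\ge1-\delta^2$ and
$\ln M\ge H_{\min}^{\delta-\eta}(R|E^n)-4\ln\frac1\eta-\ln2$ for
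$0<\eta<\delta<1$. We have taken $\delta=\sqrt{1-u'}$ and
$\delta-\eta=\sqrt{1-u}$, so that $\eta\ge(u-u')/2$.

The next result sharpens the blowing-up lemma of \cite{BT}, reducing its loss
from $\sqrt n\ln n$ to $\sqrt n$.

\begin{thm}\label{thm:amp}
If there is an $(n,M)$ code of fidelity at least $F>0$, then for every
$\epsilon\in(0,1)$,
\[
 \ln M^*(n,\epsilon)\ge\ln M-\Delta_n\Big(\ln\frac2{\epsilon F}\Big)
 -4\ln\frac6\epsilon .
\]
\end{thm}

\begin{proof}
Apply Corollary~\ref{cor:smooth} to the test of the code, with
$L=\ln\frac2{\epsilon F}$. Let $\Pi=1\{G\ge e^{-\Delta_n(L)}\}$. Then
$\av\Pi\ge1-\epsilon/2$ by \eqref{eq:tail}. Also $\Pi\le e^{\Delta_n(L)}G$, so
$\Tr_R\Pi\le e^{\Delta_n(L)}/M$ by \eqref{eq:trR}.

The unit vector $\xi=\Pi\Psi/\|\Pi\Psi\|$ has fidelity at least $1-\epsilon/2$
with $\Psi$, and so do their marginals. Since $\Pi\xi=\xi$,
Lemma~\ref{lem:marginal} gives
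\[
 \xi_{RE^n}\le\frac{e^{\Delta_n(L)}}M\,1_R\otimes\xi_{E^n}.
\]
Apply Proposition~\ref{prop:oneshot} with $u=1-\epsilon/2$ and $u'=1-\epsilon$.
\end{proof}

To obtain the lower bound in Theorem~\ref{thm:main}, we turn each quantile of
the information spectrum into a code, amplify that code, and average.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $\psi$ purify an input that attains $Q_n$, and put $\Psi=U_n\psi$. For
$k=0,1,\dots$, let $\Pi_k$ project onto the eigenvalues of $\Psi_{B^n}$ in
$(e^{-k-1},e^{-k}]$. Consider the observable
\[
 X=\sum_k\big(k-2\ln(k+2)\big)\Pi_k\otimes1+1\otimes\ln\Psi_{E^n},
\]
viewed as a random variable in the state $\Psi$. The mean of $k$ lies between
$H(\Psi_{B^n})-1$ and $n\ln d$. By Jensen's inequality,
\begin{equation}\label{eq:EX}
 \EE X\ge Q_n-1-2\ln(n\ln d+2).
\end{equation}

For $u\in(0,1)$, let $m=m(u)$ be the largest number with $\PP[X\ge m]\ge u$.
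Then $\int_0^1m(u)\,du=\EE X$. On the supports of the two marginals,
$1\{X\ge m\}=\sum_k\Pi_k\otimes\Gamma_k$, where $\Gamma_k$ projects onto the
eigenvalues of $\Psi_{E^n}$ that are at least $e^{m-k}(k+2)^2$. In particular
$\Tr\Gamma_k\le e^{k-m}(k+2)^{-2}$.

The operator $(\Pi_k\Psi)_{RE^n}$ has the same nonzero spectrum as
$\Pi_k\Psi_{B^n}$, so it is at most $e^{-k}$. Therefore
\[
 \big(1\{X\ge m\}\Psi\big)_{RE^n}=\sum_k\Gamma_k(\Pi_k\Psi)_{RE^n}\Gamma_k
 \le1_R\otimes\sum_ke^{-k}\Gamma_k ,
\]
and the last sum has trace at most $e^{-m}$. Normalizing the vector multiplies
this trace by at most $1/u$, and the normalized vector has fidelity at least
$u$ with $\Psi$. Proposition~\ref{prop:oneshot} thus gives a code with
$F\ge u/2$ and $\ln M\ge m(u)-5\ln(6/u)$. By Theorem~\ref{thm:amp},
\[
 m(u)\le\ln M^*(n,\epsilon)+\Delta_n\Big(\ln\frac4{\epsilon u}\Big)
 +5\ln\frac6u+4\ln\frac6\epsilon .
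\]
Integrate over $u$, using \eqref{eq:EX}, the concavity of $\Delta_n$ and
$4e<11$. With $L=\ln\frac{11}\epsilon>2$, we get
\[
 Q_n\le\ln M^*(n,\epsilon)+\Delta_n(L)+4L+15+2\ln(n\ln d+2).
\]
Finally, $4L\le6L\ln d$ and $15+2\ln(n\ln d+2)\le42\sqrt{nL}\ln d$ for $d\ge2$.
So the last three terms add up to at most $3\Delta_n(L)$.
\end{proof}

\subsection{Application: error exponents near capacity}

Approaching $Q$ may require inputs that are entangled over longer and longer
blocks. Nevertheless, the exponents on both sides of capacity are at least
quadratic, with constants that depend only on $d$.

\begin{cor}
If $Q<r\le Q+16\ln d$, every code with $M\ge e^{nr}$ satisfies
\[
 F\le\exp\Big(-\frac{n(r-Q)^2}{(16\ln d)^2}\Big).
\]
If $0\le r<Q$, then for all large $n$ there is a code with $M\ge e^{nr}$ and
\[
 1-F\le11\exp\Big(-\frac{n(Q-r)^2}{(60\ln d)^2}\Big).
\]
\end{cor}

\begin{proof}
For the first claim, write $F=e^{-nx}$; we may assume $x\le1$. Since
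$Q_n\le nQ$, Theorem~\ref{thm:main} gives $r-Q\le16\sqrt x\ln d$. For the
second, take $\epsilon=11e^{-nx}$ with $\sqrt x=(Q-r)/(60\ln d)\le\frac1{60}$.
Then $4\Delta_n(nx)\le\frac{57}{60}n(Q-r)$, while $Q_n=nQ-o(n)$.
\end{proof}

\subsection{Application: classical and private communication}

A classical code consists of states $\rho_1,\dots,\rho_M$ on $A^n$ and a
measurement $(D_k)$ on $B^n$. Let $K$ be the uniformly distributed message and
$\hat K$ the decoded one. The \emph{key fidelity} of the code is the largest
fidelity between the state of $K\hat KE^n$ and a state
$\frac1M\sum_k\ket{kk}\bra{kk}\otimes\tau_{E^n}$. Let $\chi_n$ and
$\mathsf P_n$ be the suprema, over all input ensembles for $\N^{\otimes n}$, of
$I(K;B^n)$ and of $I(K;B^n)-I(K;E^n)$.

\begin{thm}
If a classical code has average success probability at least $1-\epsilon$, then
\[
 \ln M\le\chi_n+\Delta_n\Big(\ln\frac2{1-\epsilon}\Big)+\ln\frac2{1-\epsilon}.
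\]
If it has key fidelity at least $1-\epsilon$, then
\[
 \ln M\le\mathsf P_n+2\Delta_n\Big(\ln\frac1{1-\epsilon}\Big).
\]
\end{thm}

\begin{proof}
For the first claim, put $L=\ln\frac2{1-\epsilon}$. Keep the $M'\ge e^{-L}M$
messages whose tests $D_k$ have value at least $e^{-L}$. Let $\sigma_k$ be the
$B^n$-marginal of an optimal output for $D_k$, and let $\bar\sigma$ be the
average of the $\sigma_k$. By \eqref{eq:dv} and \eqref{eq:mean},
\[
 \chi_n\ge\frac1{M'}\sum_kD(\sigma_k\|\bar\sigma)
 \ge-\Delta_n(L)-\frac1{M'}\sum_k\ln\Tr\bar\sigma\,\Sm_tD_k .
\]
As $\sum_k\Sm_tD_k\le1$, Jensen's inequality bounds the right side below by
$\ln M'-\Delta_n(L)$.

For the second claim, we use the privacy test of \cite{WTB}. Purify the encoder
with a register $A'$ that contains a copy of $K$. Implement the measurement by
an isometry $W:B^n\to\hat KJ$, where $J$ contains a copy of $\hat K$. By
Uhlmann's theorem, after enlarging $A'$ if necessary, the resulting pure state
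has fidelity at least $1-\epsilon$ with a unit vector
$M^{-1/2}\sum_k\ket{kk}\otimes W_k\gamma$. Here the $W_k$ are unitaries on
$A'J$ and $\gamma\in A'JE^n$. Hence
\[
 T=W^\dagger\Big(\frac1M\sum_{k,l}\ket{kk}\bra{ll}\otimes W_kW_l^\dagger\Big)W
\]
is a test on $KA'B^n$ of value at least $1-\epsilon$. Put
$T_1=\sum_k\ket k\bra k\otimes D_k$, and let $\mathcal P$ dephase $K$. Then
$T\le T_1$ and $\mathcal P(T)=T_1/M\le1/M$.

Take $L=\ln\frac1{1-\epsilon}$, an optimal output $\Psi$ for $T$, and
$G=\Sm_tT$. Measuring $K$ in $\Psi$ defines an input ensemble. For this
ensemble, purity of $\Psi$ together with \eqref{eq:dv} and \eqref{eq:mean}
gives
\[
 H(K|E^n)=D\big(\Psi_{KA'B^n}\,\big\|\,\mathcal P(\Psi_{KA'B^n})\big)
 \ge\ln M-\Delta_n(L),
\]
because $\mathcal P(G)\le1/M$. Next, $\Sm_tT_1$ is block diagonal in $K$,
dominates $G$, and satisfies $\Tr_K\Sm_tT_1=1$. By \eqref{eq:dv} and operator
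monotonicity of the logarithm,
\[
 -H(K|B^n)\ge\av{\ln\Sm_tT_1}\ge-\Delta_n(L).
\]
The left sides of the last two displays add up to $I(K;B^n)-I(K;E^n)$.
\end{proof}

\section{Failure of the Normal Approximation}\label{sec:false}

\subsection{Synopsis}

Suppose a channel has two optimal inputs with different variances. A sender
with feedback would use the smaller variance when the noise has been
favourable, and the larger one otherwise. This is the timid/bold strategy of
Wagner, Shende and Altu\u g \cite{WSA}, which improves the second-order term
for classical channels with feedback.

We obtain a similar effect with no feedback. Our channel carries a second
register that contributes nothing to the capacity, and we fill it with a random
word of a linear code. As in the wiretap scheme of Ozarow and Wyner \cite{OW},
the entropies of receiver and environment are then ranks of submatrices. When
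the noise is favourable, both ranks saturate and cancel. When it is
unfavourable, their difference fluctuates, and this sometimes rescues the
transmission.

\subsection{The channel}

Fix a prime $\ell\ge5$ and $p\in(0,\frac14]$. Put $\alpha=\ln2$ and
$\beta=\ln\ell$. The input space $A=\mathbb C^2\otimes\mathbb C^\ell$ has the
basis $\ket{a,b}$, with $a\in\{0,1\}$ and $b\in\mathbb F_\ell$. Write
$\ket{\hat b}$ for the Fourier basis of $\mathbb C^\ell$. The channel draws a
flag $j\in\{0,1,+,-\}$ with probability $\pi_j$, reveals it to both outputs,
and applies an isometry $U_j:A\to B_j\otimes E_j$:
\begin{align*}
 U_0\ket{a,b}&=\ket{a,b}_B\ket b_E, & \pi_0&=\tfrac12,\\
 U_1\ket{a,\hat b}&=\ket{a,\hat b}_B\ket{a,\hat b}_E, & \pi_1&=\tfrac12-2p,\\
 U_+\ket{a,b}&=\ket{a,b}_B\ket a_E, & \pi_+&=p,\\
 U_-\ket{a,b}&=\ket a_B\ket{a,b}_E, & \pi_-&=p.
\end{align*}
Formally, $B=\bigoplus_jB_j$, $E=\bigoplus_jE_j$ and
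$U=\sum_j\sqrt{\pi_j}\,U_j$. We call this channel $\N_{p,\ell}$.

\begin{lem}\label{lem:channel}
The channel $\N_{p,\ell}$ is degradable, and
\[
 Q=\frac\alpha2,\qquad V_{\min}=\frac{\alpha^2}4,\qquad
 V_{\max}=\frac{\alpha^2}4+2p\beta^2 .
\]
\end{lem}

\begin{proof}
The receiver reproduces the output of the environment as follows. On flag $0$
it discards $a$, on flag $1$ it does nothing, and it exchanges the labels $+$
and $-$. So the channel is degradable.

In the coherent information, flag $1$ contributes zero and the flags $\pm$
cancel. What remains is half the conditional entropy of the qubit given the
measured value of $b$. Hence $Q=\alpha/2$, and $\rho$ is optimal exactly when
that qubit is maximally mixed for each value of $b$ that occurs.

For an optimal $\rho$, we evaluate \eqref{eq:h} on each flag. It equals
$\alpha$ on flag $0$, and it equals $0$ on flag $1$, where the two outputs are
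copies of each other. Let $\nu_a$ be the probability of $a$, and let $\rho_a$
be the conditional state of the second register. On the flags $\pm$, the
observable \eqref{eq:h} equals $\mp\ln\rho_a$. Therefore
\[
 V(\rho)=\frac{\alpha^2}4+2p\sum_a\nu_a\Tr\rho_a\ln^2\rho_a .
\]
By Lemma~\ref{lem:second}, the sum lies in $[0,\beta^2]$. The two endpoints are
attained by the optimal inputs $\frac12\otimes\ket0\bra0$ and
$\frac12\otimes\frac1\ell$.
\end{proof}

\subsection{The code}

For a flag sequence $\bj=(j_1,\dots,j_n)$, let $I_j$ be the set of positions
with flag $j$, and let $n_j=|I_j|$. By the central limit theorem, the variables
$(n_j-n\pi_j)/\sqrt n$ converge jointly to a centred Gaussian vector $(Z_j)$.
For $c\in\mathbb R$, define
\begin{equation}\label{eq:Xi}
 \Xi_c=\alpha Z_0+\beta\big(\min\{Z_0+Z_+,c\}-\min\{Z_0+Z_-,c\}\big).
\end{equation}

\begin{prop}\label{prop:code}
If $\PP[\Xi_c>r]>1-\epsilon$, then the channel $\N_{p,\ell}$ satisfies
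\[
 \ln M^*(n,\epsilon)\ge nQ+r\sqrt n-O(1).
\]
\end{prop}

\begin{proof}
Let $k=\lfloor(\frac12+p)n+c\sqrt n\rfloor$, with $n$ large. For a $k\times n$
matrix over $\mathbb F_\ell$, let $\rk(I)$ be the rank of the columns indexed
by $I$, and put $e(I)=\min\{|I|,k\}-\rk(I)\ge0$.

Suppose first that the matrix is uniformly random. If $|I|\ge k$, then
$\ell^{e(I)}$ is the size of the left kernel of the submatrix, whose mean is
$1+(\ell^k-1)\ell^{-|I|}\le2$. If $|I|<k$, the same holds for the right kernel.
So $e(I)$ has mean at most $1$. We may therefore fix a matrix for which
\begin{equation}\label{eq:defect}
 \EE_\bj\big[e(I_0\cup I_+)+e(I_0\cup I_-)\big]\le2 .
\end{equation}

As input, take the uniform mixture of the basis states $\ket{a^n,b^n}$, where
$a^n$ is arbitrary and $b^n$ lies in the row space of the matrix. Let $\psi$
purify it, and let $\Psi=U_n\psi$. Write
$\Psi^\bj=(U_{j_1}\otimes\cdots\otimes U_{j_n})\psi$.

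Given $\bj$ and a basis input, the receiver holds $a^n$, the symbols $b_i$ for
$i\in I_0\cup I_+$, and a maximally mixed state in the second register at each
$i\in I_1$. The environment holds $a_i$ for $i\notin I_0$, the symbols $b_i$
for $i\in I_0\cup I_-$, and again maximally mixed states on $I_1$. Thus
$\Psi^\bj_{B^n}$ and $\Psi^\bj_{E^n}$ are multiples of projectors, of ranks
\[
 N_B=2^n\ell^{\,n_1+\rk(I_0\cup I_+)},\qquad
 N_E=2^{n-n_0}\ell^{\,n_1+\rk(I_0\cup I_-)} .
\]
Since $\Psi^\bj$ is pure, $\Psi^\bj_{RE^n}$ has norm $1/N_B$. It is supported
in $R\otimes\operatorname{supp}\Psi^\bj_{E^n}$. Hence
$\Psi^\bj_{RE^n}\le1_R\otimes\sigma_\bj$ with
$\Tr\sigma_\bj=N_E/N_B=e^{-X(\bj)}$, where
\[
 X(\bj)=\alpha n_0+\beta\big(\rk(I_0\cup I_+)-\rk(I_0\cup I_-)\big).
\]
By \eqref{eq:defect}, $(X(\bj)-nQ)/\sqrt n$ converges in distribution to
$\Xi_c$.

Choose $u$ with $1-\epsilon<u<\PP[\Xi_c>r]$. For large $n$, the event
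$X(\bj)>nQ+r\sqrt n$ has probability at least $u$. The state $\Psi_{RE^n}$ is
block diagonal in $\bj$. Let $\omega$ be this state conditioned on the event.
Then $\omega$ has fidelity at least $u$ with $\Psi_{RE^n}$, and
$\omega\le1_R\otimes\sigma$ with $\Tr\sigma\le e^{-nQ-r\sqrt n}$.
Proposition~\ref{prop:oneshot} with $u'=1-\epsilon$ completes the proof.
\end{proof}

\subsection{Application: the Tomamichel--Berta--Renes conjecture}

Put $S=Z_0+\frac12(Z_++Z_-)$ and $W=\frac12(Z_+-Z_-)$. The variable $W$ has
variance $p/2$. By the symmetry between $+$ and $-$, it is independent of
$(Z_0,S)$. In these terms,
\begin{equation}\label{eq:Xi2}
 \Xi_c=\alpha Z_0+\beta\sgn(W)\,g,\qquad
 g=\min\big\{2|W|,\,(c-S+|W|)_+\big\}.
\end{equation}
The limiting cases $\Xi_{-\infty}$ (where $g=0$) and $\Xi_{+\infty}$ (where
$g=2|W|$) are centred Gaussians with variances $V_{\min}$ and $V_{\max}$. They
are the two laws that appear in \eqref{eq:tbr}. Each can be beaten by a finite
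$c$.

\begin{lem}\label{lem:beat}
Let $p=\frac14$ and $\ell=5$. For every $r\in\mathbb R$,
\[
 \sup_{c\in\mathbb R}\PP[\Xi_c>r]>
 \max\big\{\PP[\Xi_{-\infty}>r],\ \PP[\Xi_{+\infty}>r]\big\}.
\]
\end{lem}

\begin{proof}
Here $\pi_1=0$, so $S=Z_0/2$. The variances of $S$ and $W$ are $\frac1{16}$ and
$\frac18$. Put
\[
 x=S-\frac r{2\alpha},\qquad y=|W|,\qquad
 \mu=\frac{2\alpha}\beta=\frac{\ln4}{\ln5}<1,\qquad c=\frac r{2\alpha}-C .
\]
Then $\Xi_c-r=\beta(\mu x+\sgn(W)g)$, with $g=\min\{2y,(y-x-C)_+\}$. The sign
of $W$ is a fair coin independent of $(x,y)$. Therefore
\begin{equation}\label{eq:gainloss}
 \PP[\Xi_c>r]=\PP[x>0]+\tfrac12\PP[x<0,\ g>\mu|x|]-\tfrac12\PP[x>0,\ g>\mu x].
\end{equation}
Call the last two events the \emph{gain} and the \emph{loss}. The same formula
holds for $\Xi_{-\infty}$ with $g=0$, and for $\Xi_{+\infty}$ with $g=2y$.

To beat $\Xi_{+\infty}$, take $C=0$. For $x<0$ we have $y-x>\mu|x|$, so the
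gain is the same event as for $g=2y$. The loss shrinks from
$\{x>0,\ y>\mu x/2\}$ to $\{x>0,\ y>(1+\mu)x\}$, whose probability is strictly
smaller.

To beat $\Xi_{-\infty}$, we need the gain to be more likely than the loss. Take
$C$ large. The loss forces $y>C$, so its probability is at most $2e^{-4C^2}$.
Fix $\eta\in(0,\frac14)$ and put $y_0=(1-(1-\mu)\eta)C$. For $C\ge1$, the gain
contains the square
\[
 \eta C<-x<\eta C+1,\qquad y_0<y<y_0+1 .
\]
The probability of this square is at least
\[
 \exp\Big(-C^2\big[8\eta^2+4(1-(1-\mu)\eta)^2\big]-O(C)\Big).
\]
Since $\mu<1$, the bracket is less than $4$ for small $\eta$. The gain then
dominates for large $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:false}]
Take the channel $\N_{1/4,5}$ and put
$r_0=\sqrt{V_\epsilon}\,\Phi^{-1}(\epsilon)$. By Lemma~\ref{lem:channel}, one
of $\Xi_{-\infty}$ and $\Xi_{+\infty}$ exceeds $r_0$ with probability exactly
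$1-\epsilon$. Lemma~\ref{lem:beat} gives a finite $c$ with
$\PP[\Xi_c>r_0]>1-\epsilon$. This strict inequality persists for some $r>r_0$,
and Proposition~\ref{prop:code} applies.
\end{proof}

\begin{rem}
For $r=c=0$, formula \eqref{eq:gainloss} evaluates to
\[
 \frac12+\frac1{2\pi}\Big(\arctan\frac{1+\mu}{\sqrt2}
 -\arctan\frac\mu{2\sqrt2}\Big)>0.59 .
\]
So for large $n$ this channel supports fidelity $0.59$ at a rate equal to its
capacity, where the normal approximation predicts $\frac12$.
\end{rem}

\subsection{Application: halving the error probability}

Finally, we determine how large the effect can be within our family. Note that
$Q$ and $V_{\min}$ do not depend on $p$ or $\ell$.

\begin{thm}\label{thm:half}
Let $\epsilon<\frac12$ and $r^*=\sqrt{V_{\min}}\,\Phi^{-1}(2\epsilon)$. Every
channel $\N_{p,\ell}$ satisfies
\[
 \ln M^*(n,\epsilon)\le nQ+r^*\sqrt n+o(\sqrt n).
\]
Conversely, for every $r<r^*$, some channel $\N_{p,\ell}$ satisfies
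$\ln M^*(n,\epsilon)\ge nQ+r\sqrt n-O(1)$.
\end{thm}

In particular, the second-order term can be positive for every
$\epsilon>\frac14$. The converse is a no-cloning argument in the spirit of
\cite{MW}.

\begin{proof}
For achievability, take $c=r/\alpha$, and let $p\to0$ and $p\beta^2\to\infty$.
Then $S-Z_0\to0$, $W\to0$ and $\beta|W|\to\infty$ in probability. Outside an
event of vanishing probability, \eqref{eq:Xi2} gives $g=0$ when $Z_0>c$, and
$g=2|W|$ when $Z_0<c$. Hence
\[
 \PP[\Xi_c>r]\to\PP[\alpha Z_0>r]+\tfrac12\PP[\alpha Z_0<r]
 =1-\tfrac12\Phi\big(r/\sqrt{V_{\min}}\big).
\]
For $r<r^*$ the limit exceeds $1-\epsilon$, so Proposition~\ref{prop:code}
applies.

For the converse, write the fidelity of a code as $F=\EE F_\bj$, where $F_\bj$
is the fidelity given the flags. Let $\bj'$ be $\bj$ with $+$ and $-$
exchanged. Given $\bj$, split the receiver's system as $A_0\otimes B'$, where
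$A_0$ consists of the qubits at the positions in $I_0$. Let $E'$ be the system
of the environment. The isometry for $\bj'$ is the isometry for $\bj$ followed
by the swap of $B'$ and $E'$.

Thus $F_\bj$ and $F_{\bj'}$ are the means, in one common state, of a test $T$
on $RA_0B'$ and a test $T'$ on $RA_0E'$. Both satisfy
$\Tr_RT=\Tr_RT'=1/M$. The operator $T+T'$ has the same norm as the Gram matrix
of the row $(T^{1/2},T'^{1/2})$, so
\[
 F_\bj+F_{\bj'}\le\|T+T'\|\le1+\|T^{1/2}T'^{1/2}\| .
\]
Let $\xi$ be a unit vector in $RA_0B'E'$, and put $\Omega=T'^{1/2}\xi$.
Lemma~\ref{lem:marginal} gives $\Omega_{RB'}\le M^{-1}1_R\otimes\xi_{B'}$. By
\eqref{eq:twirl},
\[
 \Omega_{RA_0B'}\le\frac{2^{n_0}}M\,1_{RA_0}\otimes\xi_{B'},
 \qquad\text{and so}\qquad
 \bra\Omega T\ket\Omega\le\Big(\frac{2^{n_0}}M\Big)^2 .
\]
Hence $\|T^{1/2}T'^{1/2}\|\le2^{n_0}/M$. As $\bj$ and $\bj'$ are equally
likely,
\[
 F\le\tfrac12+\tfrac12\,\EE\min\{1,2^{n_0}/M\}.
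\]
If $\ln M\ge nQ+r\sqrt n$, the central limit theorem bounds the right side by
$1-\frac12\Phi(r/\sqrt{V_{\min}})+o(1)$. For $r>r^*$ this is eventually less
than $1-\epsilon$.
\end{proof}

\appendix

\section{Auxiliary results}\label{app}

The first lemma is a form of \cite[Lemma 1(ii)]{BT}. We include the short
proof.

\begin{lem}\label{lem:marginal}
Let $Y\ge0$ act on $R\otimes B$, with $\Tr_RY\le c\,1_B$. For every vector
$\xi\in R\otimes B\otimes E$,
\[
 (Y^{1/2}\xi)_{RE}\le c\,1_R\otimes\xi_E .
\]
\end{lem}

\begin{proof}
Complementary marginals of a vector have the same norm. The vector
$\gamma=\xi_E^{-1/2}\xi$ satisfies $\gamma_E\le1$, and hence
$\gamma_{RB}\le1$. So $w=Y^{1/2}\gamma$ satisfies $w_B\le\Tr_RY\le c$, and
hence $w_{RE}\le c$. It remains to note that $Y^{1/2}\xi=\xi_E^{1/2}w$.
\end{proof}

\begin{lem}\label{lem:second}
If $\ell\ge5$, every probability vector $(x_1,\dots,x_\ell)$ satisfies
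$\sum_ix_i\ln^2x_i\le\ln^2\ell$.
\end{lem}

\begin{proof}
Put $\beta=\ln\ell$. The function $f(x)=x\ln^2x$ is concave on $[0,1/e]$ and
convex on $[1/e,1]$. Its tangent at $1/\ell$ is
$(\beta^2-2\beta)x+2\beta/\ell$, which dominates $f$ on $[0,1/e]$. At $x=1$ the
tangent equals $\beta(\beta-2+2/\ell)$. This is nonnegative for $\ell\ge5$,
while $f(1)=0$. By convexity, the tangent dominates $f$ on $[1/e,1]$ as well.
Summing over $i$ gives the claim.
\end{proof}

\end{document}
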